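\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pps}[theorem]{Proposition}
\newtheorem{lemmaa}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Mukai's conjecture for large $p$]{Mukai's conjecture for large $p$ and the Green--Lazarsfeld index of polarized surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

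\begin{abstract}
Let $X$ be a smooth complex projective surface, $A$ an ample divisor with $A^2\geq 2$ and $B$ a nef divisor. We prove that $K_X+(p+3)A+B$ satisfies property $N_p$ for all sufficiently large $p$. Thus Mukai's conjecture, which was recently disproved for $p\leq 1$, holds for $(X,A,B)$ for all but finitely many $p$. The coefficient $p+3$ is one less than the conjectured one, and it is optimal. The divisor $A$ is not assumed to have any section. We also compute exactly the Green--Lazarsfeld index of $dA+P$, for any divisor $P$ and $d\gg0$, when the least degree $\delta$ of a curve on $X$ satisfies $2\delta^2\leq A^2$ and is attained by a curve of positive arithmetic genus.
\end{abstract}
\maketitle

\section*{Introduction}

This article concerns the syzygies of a smooth complex projective surface $X$ embedded by an adjoint bundle $K_X+mA$, where $A$ is ample but possibly far from very ample. A very ample line bundle $L$ has \emph{property $N_p$} if its section ring is a quotient of $\operatorname{Sym}H^0(L)$ whose minimal $i$-th syzygies have degree $i+1$ for $1\leq i\leq p$. The supremum of these $p$ is the \emph{Green--Lazarsfeld index} $\ind(L)$.

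On a curve of genus $g$, a line bundle of degree at least $2g+1+p$ has property $N_p$, by Green's theorem \cite{G1}. In view of this and of Reider's theorem \cite{Re}, Mukai conjectured that on a surface $K_X+(p+4)A+B$ has property $N_p$ whenever $A$ is ample and $B$ is nef. Ein and Lazarsfeld \cite{EL1} proved this, with $p+3$ in place of $p+4$, when $A$ is very ample. Base point free $A$ is the subject of \cite{BL}. For merely ample $A$ there are results on special surfaces, such as ruled surfaces and those with numerically trivial canonical class \cite{Bu,GP,Pr,AKL}. On an arbitrary surface one can apply \cite{EL1} to a very ample multiple $hA$, but this gives $N_p$ only for $m\geq h(p+3)$. The asymptotic theory \cite{EL3,Pa1,Pa2} shows that $\ind(K_X+mA)$ has order of magnitude $m$, without computing it.

Caucci and Park \cite{CP} have now found a surface, with $A^2=2$, on which $K_X+5A$ is not normally generated. This disproves the conjecture for $p=0$ and $p=1$. They remark that their method does not seem to give counterexamples for $p\geq2$, and these cases remain open. We prove the conjecture for large $p$, with a better coefficient: \emph{if $A$ is ample with $A^2\geq2$ and $B$ is nef, then}
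\begin{equation*}
K_X+(p+3)A+B\ \text{ has property } N_p\ \text{ for all } p\geq p_0(X,A,B). \tag{A}
\end{equation*}
The coefficient $p+3$ cannot be lowered, for instance on the surface of Caucci and Park.

Statement (A) comes from a vanishing theorem which says that, in large degree, only the curves of least degree obstruct the syzygies in question. Let $\delta$ be the least $A$-degree of a curve on $X$. Suppose that $A^2\geq2\delta^2$ and that some curve of degree $\delta$ has positive arithmetic genus. Then, for any divisor $P$ and for $d\gg0$, the bundle $L_d=dA+P$ satisfies
\begin{equation*}
\ind(L_d)=\min\big\{\,L_d\cdot C-2p_a(C)-1\ \big|\ A\cdot C=\delta,\ p_a(C)\geq1\,\big\}. \tag{B}
\end{equation*}
Our results have two limitations. We do not treat polarizations with $A^2=1$. Moreover the bound $p_0$ depends on $(X,A,B)$ and is not effective, so we do not decide the conjecture for any fixed $p$ on all surfaces at once.

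Let $M$ be the kernel of the evaluation map of $L=L_d$. We have to prove that $H^1(\Lambda^kM\otimes L)=0$ for $k$ up to $\delta d$ plus an explicit constant. The tensor power $M^{\otimes s}$ is the transform of the ideal of a union of diagonals in $X\times X^s$, a description which goes back to \cite{G1} (see also \cite{ELY}). It reduces estimates for $M^{\otimes s}$ to estimates for products of $s$ ideals of points. In this way we find that each factor of $\Lambda^kM$ is compensated by a twist slightly larger than $A/\delta$. This gives the vanishing up to an error $o(d)$ in $k$.

To remove the error we construct two subbundles $U_1,U_2\subset M$, made of sections which vanish along the curves of least degree. A suitable product of factors from $U_1$ and $U_2$ is compensated by strictly less than $A/\delta$ per factor. A cohomology class therefore vanishes if a positive proportion of its factors can be taken in $U_1$ and in $U_2$. For each $U_i$ separately, the obstruction to doing so lives on a thickened curve or on the fibres of a fibration. There it is killed, with no loss, by Green's linear syzygy theorem \cite{G2}. A Chinese remainder argument in the exterior algebra of $M$ combines the two conditions.

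Section \ref{s:prel} collects the tools, and section \ref{s:first} proves the vanishing to first order. The obstructions along curves are treated in section \ref{s:curves}. The main vanishing theorem is proved in section \ref{s:main}, and (A) and (B) are deduced in section \ref{s:appl}. Two lemmas which do not depend on the rest are placed in the appendices.

\section{Preliminaries}\label{s:prel}

The ground field is $\mathbb C$. A \emph{curve} on $X$ is a nonzero effective divisor. We identify divisors with their line bundles and write $K=K_X$. For a vector bundle on a smooth curve, $\mu^+$ and $\mu^-$ are the largest and the smallest Harder--Narasimhan slope. Both are additive under tensor products. For the vanishing theorems of Fujita and Kawamata--Viehweg, for Castelnuovo--Mumford regularity and for Seshadri constants $\epsilon(D;y)$ we refer to \cite{La}.

\subsection{Kernel bundles}
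Throughout the article we fix an ample divisor $A$, an arbitrary divisor $P$ and an integer $\delta\geq1$ such that
\begin{equation}\label{H}
A\cdot C\geq\delta\ \text{ for every curve } C,\qquad A^2\geq2\delta^2 .
\end{equation}
If $A^2\geq 2$ one can always take $\delta=1$. We put
$$\alpha=A/\delta,\qquad \gamma=\min\{8/7,\,1+1/\delta\},\qquad L=L_d=dA+P,$$
and we fix a very ample divisor $H=hA$ with $h>8\delta$. \emph{Every statement involving $L$ is meant for $d\gg0$, and a constant is a number independent of $d$.}

For a globally generated line bundle $G$ on a projective scheme, $M_G$ is the kernel of $H^0(G)\otimes\cO\to G$. We write $M=M_L$. Since $L$ is very ample and $H^1(L^{q})=0$ for $q\geq1$, we have by \cite[Lemma 1.6]{EL1}
\begin{equation}\label{crit}
L \text{ has property } N_p\iff H^1(\Lambda^kM\otimes L^{q})=0\ \text{ for all } k\leq p+1,\ q\geq1 .
\end{equation}
If $Y$ is a curve and $G$ is a globally generated line bundle on $Y$, let $\Sigma_G$ be the kernel of $H^0(Y,G)\otimes\cO_X\to G$, as in \cite{EL3}. It is a vector bundle on $X$, locally of the form $\cO^{n-1}\oplus\cO(-Y)\subset\cO^n$. For a fixed $Y$ the snake lemma gives an exact sequence
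\begin{equation}\label{level}
0\to M_{L-Y}\to M\to\Sigma_{L|_Y}\to0 .
\end{equation}

\begin{lemma}\label{H2}
We have $H^2(\Lambda^jM(D))=0$ for all $j\leq2\delta d$ and all divisors $D$ with $D\cdot A\geq d/2$.
\end{lemma}
\begin{proof}
Let $\Gamma\in|H|$ be smooth. The bundle $M|_\Gamma$ is the sum of a trivial bundle and of $M_{L|_\Gamma}$, which is semistable of slope at least $-2$ by \cite[Theorem 1.2]{Bu}. Hence $\mu^+(\Lambda^jM^*|_\Gamma)\leq4\delta d$. For all $i\geq0$ we have $(D-K+i\Gamma)\cdot\Gamma\geq hd/2-K\cdot\Gamma>4\delta d$. A section of $\Lambda^jM^*(K-D)$ therefore vanishes to every order along $\Gamma$. We conclude by Serre duality.
\end{proof}

\subsection{Transforms}\label{ss:transf}
Let $\pi:X\times X^s\to X$ and $\rho:X\times X^s\to X^s$ be the projections. For a coherent sheaf $\mc F$ on $X\times X^s$ put
$$\Phi(\mc F)=\pi_*(\mc F\otimes\rho^*L^{\boxtimes s}).$$
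By Serre vanishing, $\Phi$ preserves the exactness of any fixed finite complex.

Let $\mc I_\Delta\subset\cO_{X\times X}$ be the ideal of the diagonal. For an ideal $\mf u\subset\cO_{X\times X}$, let $\mf u^{(i)}\subset\cO_{X\times X^s}$ be its pull-back under $(x,y_1,\dots,y_s)\mapsto(x,y_i)$, and put $\mc J_s=\prod_{i=1}^s\mc I_\Delta^{(i)}$. The sheaves $\mc I_\Delta$ and $\cO_\Delta$ are flat over both factors. Hence $\mc J_s$ is also the derived tensor product of the $\mc I_\Delta^{(i)}$, and the K\"unneth formula gives
$$\Phi(\mc J_s)=M^{\otimes s}.$$
For the same reason the derived restriction of $\mc J_s$ to the fibre of $\rho$ over $\by=(y_1,\dots,y_s)$ is
$$\mc I_\by:=\mc I_{y_1}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\mc I_{y_s}.$$
The natural map from $\mc I_\by$ to the ideal $\prod_i\mc I_{y_i}$ is surjective in degree $0$ and is an isomorphism outside a finite set. So the two have the same cohomology in positive degrees, after any twist. If $H^{>0}(\mc I_\by(D))=0$, then $R^{>0}\rho_*(\mc J_s\otimes\pi^*D)$ vanishes near $\by$, by base change and Nakayama's lemma.

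\begin{lemma}\label{pres}
Suppose that $\mc F\otimes\pi^*B$ is globally generated relative to $\rho$, for some divisor $B$. Then there are a constant $e$ and an exact sequence
\begin{equation}\label{eq:pres}
\cO(-eA)^{\oplus}\to\cO(-B)^{\oplus}\to\Phi(\mc F)\to0,
\end{equation}
where the numbers of summands depend on $d$. In particular, for every coherent $\mc F$, the sheaf $\Phi(\mc F)(eA)$ is globally generated for some constant $e$.
\end{lemma}
\begin{proof}
There is a presentation $\cO(-eA)\boxtimes\mc V_1\to\cO(-B)\boxtimes\mc V_0\to\mc F\to0$ with vector bundles $\mc V_0,\mc V_1$ on $X^s$. Apply $\Phi$. For the last assertion take for $B$ a large multiple of $A$.
\end{proof}

\subsection{Minimal curves and Seshadri constants}
We call a curve $C$ \emph{minimal} if $\alpha\cdot C=1$. By \eqref{H} a minimal curve is integral, and the Hodge index theorem gives $C^2\leq0$. A \emph{minimal fibration} is a morphism from $X$ onto a smooth curve whose fibres are minimal curves.

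\begin{lemma}\label{cases}
One of the following holds.
\begin{enumerate}
\item[(I)] There are finitely many minimal curves, possibly none.
\item[(II)] There is a minimal fibration $f:X\to T$, and only finitely many minimal curves are not fibres of $f$.
\item[(III)] $X=T_1\times T_2$, both projections are minimal fibrations, and $\alpha\equiv F_1+F_2$, where $F_i$ is a fibre of $X\to T_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The minimal curves are parametrized by a projective scheme. Over an integral curve in this scheme, distinct members are disjoint, since $C^2\leq 0$. The universal family then maps bijectively, hence isomorphically, onto $X$. So these members are the fibres of a minimal fibration. This gives (I) or (II), unless there are two minimal fibrations with fibres $F_1,F_2$ such that $F_1\cdot F_2\geq1$. In that case the Hodge inequality $\alpha^2(F_1+F_2)^2\leq4$ is an equality. Hence $F_1\cdot F_2=1$ and $\alpha\equiv F_1+F_2$. The map $X\to T_1\times T_2$ is finite and birational, so it is an isomorphism.
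\end{proof}

The next lemma follows a known line of argument \cite{EL2,Og,Na}. It uses Xu's inequality \cite[Lemma 1]{Xu}: if $C$ moves in a nontrivial one-parameter family of integral curves, each with a point of multiplicity at least $m\geq2$, then $C^2\geq m^2-m+1$.

\begin{lemma}\label{sesh}
There is a finite set $S\subset X$ with the following property. If $y\notin S$ and $C$ is an integral curve with $\alpha\cdot C<\gamma\mult_yC$, then $C$ is minimal and smooth at $y$. In particular $\epsilon(\alpha;y)\geq1$ for $y\notin S$.
\end{lemma}
\begin{proof}
Since $\gamma^2<\alpha^2$, there is an $n$ such that, for every $y$, some divisor in $|n\alpha|$ has multiplicity at least $\gamma n$ at $y$. An integral curve $C$ with $\alpha\cdot C<\gamma\mult_yC$ is a component of this divisor. Hence such pairs $(C,y)$ form a bounded family.

Suppose that infinitely many of them have $m=\mult_yC\geq2$. Then Xu's inequality applies to one of them and gives $C^2\geq\frac34m^2$. Therefore $(\alpha\cdot C)^2\geq\frac32m^2>\gamma^2m^2$, a contradiction. Let $S$ be the set of points occurring in the finitely many pairs with $m\geq2$. If $m=1$, the inequality $\alpha\cdot C<\gamma\leq1+1/\delta$ forces $A\cdot C=\delta$.
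\end{proof}

\subsection{Regular complexes}
In this subsection a complex is a bounded complex of coherent sheaves on $X$ whose cohomology sheaves lie in degrees $\leq0$.

\begin{definition}
A complex $\mc F$ is \emph{regular} if $H^{>0}(\mc F(N))=0$ for every nef divisor $N$.
\end{definition}

The following is a variant of the subadditivity of regularity, proved by resolving the diagonal as in \cite{To}.

\begin{lemma}\label{subadd}
There is an integer $c_1>0$ with the following properties.
\begin{enumerate}
\item If $H^{>0}(\mc F(tA))=0$ for $0\leq t\leq c_1$, then $\mc F(2c_1A)$ is regular.
\item If $\mc F$ and $\mc F'$ are regular, then so is $(\mc F\otimes^{\mathbf L}\mc F')(2c_1A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a left resolution of $\cO_\Delta$ whose $i$-th term is a sum of copies of $\cO(-a_iA)\boxtimes\cO(-a_iA)$, with $a_i\geq0$. Let $\mc E,\mc E'$ be complexes such that $\mc E(-a_iA)$ and $\mc E'(-a_iA)$ have no cohomology in positive degrees for $0\leq i\leq3$. Since $X\times X$ has dimension $4$, the K\"unneth formula gives $H^{>0}(\mc E\otimes^{\mathbf L}\mc E')=0$.

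Take $c_1$ such that $c_1>a_i$ and $(c_1-a_i)A-K$ is ample for $i\leq 3$. Put $\mc E=\mc F(c_1A)$. Then (1) follows with $\mc E'=\cO(c_1A+N)$, and (2) follows with $\mc E'=\mc F'(c_1A+N)$.
\end{proof}

\section{Vanishing to first order}\label{s:first}

\subsection{Products of ideals of points}
We use Reider's method in the form given by Beltrametti and Sommese \cite{Re,BS}. Let $\zeta$ be a set of $t$ points and $G$ an ample divisor with $G^2>4t$ and $H^1(\mc I_\zeta(K+G))\neq0$. Then there is a curve $E$ through at least one point of $\zeta$ such that
\begin{equation}\label{reider}
G\cdot E-t\leq E^2<G\cdot E/2 .
\end{equation}
(One applies Serre's construction to a minimal subset of $\zeta$ which fails to impose independent conditions on $K+G$. The resulting bundle is Bogomolov unstable, and its destabilizing subbundle is $\cO(G-E)$.)

\begin{lemma}\label{points}
Let $D$ be a $\mathbb Q$-divisor such that $D-\alpha/\gamma$ is nef, and let $\theta>0$ be rational. For all sufficiently large and divisible $s$, the complex $\mc I_\by(sD+s\theta\alpha)$ is regular for every $\by\in X^s$ whose entries satisfy $\epsilon(D;y_i)\geq1$.
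\end{lemma}
\begin{proof}
All points in this proof satisfy $\epsilon(D;y)\geq1$. Choose $c_2$ such that $c_2A-K-2D-3A$ is ample. Let $t\geq3$ be such that $tD$ is integral. We claim that $\mc I_\by(tD+c_2A)$ is regular when $\by$ consists of $t$ points which are all equal or all distinct. Let $N$ be nef and put $G=tD+c_2A+N-K$.

Suppose that all the points equal $y$, and let $E_y$ be the exceptional curve of the blow-up of $y$. Since $G-(t+1)D$ is ample, $G-(t+1)E_y$ is nef and big. The Kawamata--Viehweg theorem gives $H^{>0}(\mc I_y^{\,t}(K+G))=0$. The same argument shows that $\mc I_y(c_2A)$ is regular.

Suppose that the points are distinct. The group $H^2$ vanishes by Kodaira's theorem, and $G^2\geq2t^2/\gamma^2>4t$. If $H^1\neq0$, take $E$ as in \eqref{reider}. Then $G\cdot E<2t$, so $\alpha\cdot E<2\gamma$, and the Hodge index theorem gives $E^2<2\gamma^2<3$. On the other hand $D\cdot E\geq1$, because $E$ passes through one of the points. Hence $E^2\geq G\cdot E-t\geq3$. This contradiction proves the claim.

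Now let $s=nt+t^2$. Among any $t^2$ points there are $t$ equal or $t$ distinct ones. We can therefore split $\by\in X^s$ into $n$ groups as in the claim and $t^2$ single points. Put $c_3=c_2+2c_1$. By lemma \ref{subadd}, the complex $\mc I_\by(ntD+(n+t^2)c_3A)$ is regular. Choose $t>2c_3\delta/\theta$. Then $(n+t^2)c_3\delta\leq s\theta$ for large $n$, and the lemma follows.
\end{proof}

\subsection{Exterior powers of the kernel bundle}

\begin{pps}\label{first}
For every rational $\theta>0$ there is a constant $c$ such that $H^{>0}(\Lambda^jM(D))=0$ for all $j\geq0$ and all divisors $D$ for which $D-((1+\theta)j+c)\alpha$ is nef.
\end{pps}
\begin{proof}
Let $\Gamma\in|H|$ be a smooth curve disjoint from the set $S$ of lemma \ref{sesh}. By lemma \ref{points} there is an $s\geq8c_1\delta/\theta$ such that $B=s(1+\theta/2)\alpha$ is integral and $\mc I_\by(B)$ is regular for all $\by\in\Gamma^s$.

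If $G$ is a line bundle of large degree on $\Gamma$, then $\Sigma_G$ is the derived direct image on $X$ of $\mc I_\Delta|_{X\times\Gamma}\otimes G$. The K\"unneth formula gives
$$H^i\big(X,\Sigma_{G_1}\otimes\cdots\otimes\Sigma_{G_s}(B+tA)\big)=H^i\big(\Gamma^s,\mc C_t\otimes(G_1\boxtimes\cdots\boxtimes G_s)\big),$$
where $\mc C_t$ is the derived restriction to $\Gamma^s$ of $\R\rho_*(\mc J_s\otimes\pi^*(B+tA))$. For $t\geq0$ the complex $\mc C_t$ lies in degrees $\leq0$. By Fujita's vanishing theorem these groups vanish for $i>0$ and $0\leq t\leq c_1$, once all the degrees $\deg G_l$ exceed a constant. Then $\Sigma_{G_1}\otimes\cdots\otimes\Sigma_{G_s}(B+2c_1A)$ is regular by lemma \ref{subadd}. The same argument, with $s=1$ and a large multiple of $A$ in place of $B$, gives a constant $c'$ such that $\Sigma_G(c'A)$ is regular for all $G$ of large degree.

Fix a large constant $d_0$. Iterating \eqref{level}, we get a chain $M\supset M_{L_{d-h}}\supset\dots\supset M_{L_{d'}}$ with $d_0\leq d'<d_0+h$. Its successive quotients are bundles $\Sigma_G$ as above. Hence $\Lambda^jM$ has a filtration whose quotients are direct summands of bundles
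$$\Lambda^uM_{L_{d'}}\otimes\Sigma_{G_1}\otimes\cdots\otimes\Sigma_{G_{j-u}} .$$
There are only finitely many nonzero bundles $\Lambda^uM_{L_{d'}}$, so they become regular after a constant twist. Divide the other factors into at most $j/s$ groups of $s$ and fewer than $s$ single factors. By lemma \ref{subadd}, the product becomes regular after twisting by $\lfloor j/s\rfloor(B+4c_1A)$ and by a constant multiple of $A$. Since $s(1+\theta)\alpha-(B+4c_1A)$ is nef, we are done.
\end{proof}

\section{Obstructions along curves}\label{s:curves}

In this section and the next we fix an integer $\kappa$ such that
\begin{equation}\label{G}
P\cdot C\geq2p_a(C)+\kappa\quad\text{for every minimal curve $C$ with } p_a(C)\geq1 .
\end{equation}
Given $\eps>0$, we consider integers $k$ and $m$ in the range
\begin{equation}\label{range}
(\delta-\eps)d\leq k\leq\delta d+\kappa,\qquad 1\leq m\leq\eps d .
\end{equation}
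For a subbundle $U\subset M$, let $F^i_U\subset\Lambda^kM$ be the image of $\Lambda^iU\otimes\Lambda^{k-i}M$. This is a decreasing filtration, and
$$F^i_U/F^{i+1}_U=\Lambda^iU\otimes\Lambda^{k-i}(M/U).$$
For two kinds of subbundles we show that every class in $H^1(\Lambda^kM\otimes L)$ comes from $H^1(F^m_U\otimes L)$.

\subsection{A fixed curve}
For a curve $Y$ put $\mf u_Y=\mc I_\Delta\cdot\cO(-X\times Y)$, so that $\Phi(\mf u_Y)=M_{L-Y}$.

\begin{lemma}\label{thick}
If $\eps$ is small enough, then $H^1(mY,\Lambda^kM\otimes L|_{mY})=0$ in the range \eqref{range}.
\end{lemma}
\begin{proof}
Put $Z=mY$ and let $0<Z'\leq Z$. For small $\eps$ the divisor $L-Z'-K$ is ample. Hence $H^0(X,L)\to H^0(Z',L)$ is surjective and $H^1(Z',L)=0$. In particular $M|_Z$ is the sum of $M_{L|_Z}$ and a trivial bundle. By lemma \ref{green} it suffices to prove that
$$h^0(Z',L)-h^1(\cO_{Z'})\geq k+1\quad\text{whenever } h^1(\cO_{Z'})\neq0 .$$
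By Riemann--Roch the left side is at least $L\cdot Z'-2h^1(\cO_{Z'})+1$. If $Z'$ is minimal, the inequality follows from \eqref{G}.

Otherwise $z=A\cdot Z'\geq\delta+1$. The sheaf $\cO_{Z'}$ is filtered by at most $z$ line bundles on components of $Y$, each of degree $O(z)$. Hence $h^1(\cO_{Z'})=O(z^2)$, and the left side is at least $z(d-cz)$ for a constant $c$ which does not depend on $\eps$. Since $z\leq\eps d\,(A\cdot Y)$, this is at least $(\delta+\frac12)d$ for small $\eps$.
\end{proof}

\begin{pps}\label{fixed}
Let $U=\Phi(\mf u_Y)$. If $\eps$ is small enough, the map
$$H^1(\Lambda^kM\otimes L)\to H^1\big((\Lambda^kM/F^m_U)\otimes L\big)$$
is zero in the range \eqref{range}.
\end{pps}
\begin{proof}
Put $Q=\Lambda^kM/F^m_U$. By lemma \ref{thick}, every class on the left comes from $H^1(\Lambda^kM\otimes L(-mY))$. So it suffices to show that $H^1(Q\otimes L(-mY))\to H^1(Q\otimes L)$ is zero.

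The bundle $Q$ has a filtration with the $m$ quotients $Q_i=\Lambda^iM_{L-Y}\otimes\Lambda^{k-i}\Sigma$, for $0\leq i<m$, where $\Sigma=\Sigma_{L|_Y}$. The local description of $\Sigma$ gives inclusions
$$(\Lambda^{u}\Sigma)(-Y)\subset\Lambda^{u}H^0(Y,L)\otimes\cO(-Y)\subset\Lambda^{u}\Sigma .$$
Hence, for $1\leq l\leq m$, the map $Q_i\otimes L(-lY)\to Q_i\otimes L(-(l-1)Y)$ factors through a sum of copies of $\Lambda^iM_{L-Y}\otimes L(-lY)$. For small $\eps$ this bundle has no $H^1$, by proposition \ref{first} with $\theta=1$ and with $P-Y$ in place of $P$.

Thus each of the $m$ maps $Q\otimes L(-lY)\to Q\otimes L(-(l-1)Y)$ is zero on $H^1$ of every graded piece. It therefore sends a class coming from one step of the filtration to a class coming from the next step. Their composition is zero on $H^1$.
\end{proof}

\subsection{A minimal fibration}
Let $f:X\to T$ be a minimal fibration, with fibres $F$ of arithmetic genus $g$. Put $\mf u_f=\cO(-X\times_TX)\subset\mc I_\Delta$. The sheaf $\mc E=f_*L$ is a vector bundle of rank $r+1$, where $r=L\cdot F-g$. Define bundles $\mc U$ on $T$ and $M_f$ on $X$ by
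$$0\to\mc U\to H^0(L)\otimes\cO_T\to\mc E\to0,\qquad0\to M_f\to f^*\mc E\to L\to0 .$$
Then $\Phi(\mf u_f)=f^*\mc U$ and $M/f^*\mc U=M_f$. The bundle $\mc U$ is the transform of the ideal of the graph of $f$ in $T\times X$. As in lemma \ref{pres}, it is a quotient of a sum of copies of a fixed line bundle, so $\mu^-(\mc U)$ is bounded below by a constant.

\begin{pps}\label{fibred}
Let $U=\Phi(\mf u_f)$. If $\eps$ is small enough, then $H^1\big((\Lambda^kM/F^m_U)\otimes L\big)=0$ in the range \eqref{range}.
\end{pps}
\begin{proof}
We show that $H^1(f^*\Lambda^i\mc U\otimes\Lambda^{k-i}M_f\otimes L)=0$ for $0\leq i<m$. Put $b=r-k+i$. If $g\geq1$, then $b\geq g$ by \eqref{G}. If $g=0$ we may assume $b\geq0$, since otherwise the bundle is zero. Thus $g\leq b\leq2\eps d+O(1)$.

\emph{Step 1: duality.} Every fibre $F$ is integral. By lemma \ref{green} and Serre duality on $F$, we have $H^0(F,\Lambda^aM_f\otimes\omega_F)=0$ for all $a\geq g$. For these $a$ we get $f_*(\Lambda^aM_f\otimes K)=0$, and
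$$\mc R_a:=R^1f_*(\Lambda^aM_f\otimes K)$$
is locally free. Since $\Lambda^{k-i}M_f\otimes L\simeq(\Lambda^bM_f)^*\otimes f^*\det\mc E$, Serre duality on $X$ gives
\begin{equation}\label{dual}
H^1(f^*\Lambda^i\mc U\otimes\Lambda^{k-i}M_f\otimes L)^*\simeq\Hom_T(\Lambda^i\mc U\otimes\det\mc E,\ \mc R_b).
\end{equation}

\emph{Step 2: the bundles $\mc R_g$ and $\mc R_{g+1}$.} Let $a\in\{g,g+1\}$ and let $w:W\to T$ be the $a$-fold fibre product of $X$ over $T$. As in subsection \ref{ss:transf}, $M_f^{\otimes a}$ is the derived direct image on $X$ of $\mc J\otimes L^{\boxtimes a}$, where $\mc J$ is the tensor product of the ideals of the $a$ diagonals in $X\times_TW$. Push forward to $T$ through $W$ instead. By Serre vanishing,
$$R^1f_*(M_f^{\otimes a}\otimes K)\simeq w_*(\mc R\otimes L^{\boxtimes a}),$$
where $\mc R$ is the first higher direct image of $\mc J\otimes K$ on $W$. The sheaf $\mc R$ does not depend on $d$, and $\mc R_a$ is a direct summand of the left side. By lemma \ref{slope} there is a constant $c$ such that $\mu^+(\mc R_g)$, $\mu^+(\mc R_{g+1})$ and $\mu^+(\mc E)$ are at most $cd$.

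\emph{Step 3: the remaining $\mc R_a$.} For $a\geq g+2$ the Koszul complex of $M_f\subset f^*\mc E$ gives an exact sequence
$$0\to\Lambda^aM_f\to f^*\mc E\otimes\Lambda^{a-1}M_f\to f^*S^2\mc E\otimes\Lambda^{a-2}M_f .$$
After twisting by $K$, the last term has zero direct image, and so does the cokernel of the first map. Hence $\mc R_a\subset\mc E\otimes\mc R_{a-1}$. By induction $\mu^+(\mc R_b)\leq c(b+1)d\leq2c\eps d^2+O(d)$.

\emph{Step 4: comparison of slopes.} By Riemann--Roch, $\deg\mc E=\frac12A^2d^2+O(d)$. Therefore $\mu^-(\Lambda^i\mc U\otimes\det\mc E)\geq d^2-O(d)$. If $2c\eps<1$, the group \eqref{dual} vanishes.
\end{proof}

\section{The main vanishing theorem}\label{s:main}

\subsection{Two subbundles}

\begin{pps}\label{gain}
There are ideals $\mf u_1,\mf u_2$, each of the form $\mc I_\Delta$, $\mf u_Y$ or $\mf u_f$, integers $s_1,s_2\geq0$ with sum $s\geq 1$, and a divisor $B$, all independent of $d$, such that the subbundles $U_i=\Phi(\mf u_i)$ of $M$ have the following properties.
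\begin{enumerate}
\item The quotient $M/(U_1+U_2)$ is locally free, and its rank is a constant.
\item The inclusion $U_1^{\otimes s_1}\otimes U_2^{\otimes s_2}\subset M^{\otimes s}$ factors through a sheaf $\mc F$ with a presentation $\cO(-eA)^{\oplus}\to\cO(-B)^{\oplus}\to\mc F\to0$, where $e$ is a constant.
\item The class $(s-1)\alpha-B$ is nef.
\end{enumerate}
\end{pps}
\begin{proof}
Say that a divisor $B'$ \emph{covers} the pair $(\mf u,n)$ if there is an ideal $\mf j$ with $\prod_{i=1}^n\mf u^{(i)}\subset\mf j\subset\mc J_n$ such that $\mf j\otimes\pi^*B'$ is globally generated relative to $\rho$. Suppose that $B_i$ covers $(\mf u_i,s_i)$ for $i=1,2$. Then (2) holds with $B=B_1+B_2$: apply lemma \ref{pres} to the product of the two ideals $\mf j$, placed on disjoint sets of factors of $X^s$. We have two sources of covering divisors.

(a) For a minimal fibration $f:X\to T$ with fibre $F$, the divisor $(n+2g(T))F$ covers $(\mf u_f,n)$. Indeed, $\prod_i\mf u_f^{(i)}$ twisted by this divisor is pulled back from a line bundle on $T\times X^n$ of degree $2g(T)$ on the curves $T\times\{\by\}$.

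(b) Let $D,\theta$ be as in lemma \ref{points}, and let $Y_0$ be a curve such that $\epsilon(D;y)\geq1$ for $y\notin Y_0$. For large and divisible $n$, the divisor $B'=n(D+\theta\alpha)+2H$ covers $(\mf u_Y,n)$ for some multiple $Y$ of $Y_0$. Indeed, by lemma \ref{points}, the sheaf $\mc J_n\otimes\pi^*B'$ is $0$-regular with respect to $H$, relatively over $(X\setminus Y_0)^n$. It is therefore relatively globally generated over this open set. Let $\mf j\otimes\pi^*B'$ be the image of $\rho^*\rho_*(\mc J_n\otimes\pi^*B')$. Then $\mc J_n/\mf j$ is supported where some $y_i$ lies in $Y_0$. So it is killed by the $w$-th power of the ideal of this divisor, for some $w\geq 1$. Take $Y=wY_0$.

We now go through the cases of lemma \ref{cases}. Let $S$ be as in lemma \ref{sesh}.

\emph{Case} (I). Let $Y_0$ contain $S$ and all the minimal curves. Then (b) applies to $D=\alpha/\gamma$ and $\theta=\frac12(1-1/\gamma)$. Take $\mf u_1=\mc I_\Delta$ with $s_1=0$ and $B_1=0$, and $\mf u_2=\mf u_Y$ with $s_2=n$. Property (1) is trivial. Since $s\alpha-B=n\theta\alpha-2H$, property (3) holds for large $n$.

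\emph{Case} (II). Let $Y_0$ be a curve which contains $S$ and the minimal curves that are not fibres, and which contains no fibre. Choose a rational $\eta>0$ such that $(1-1/\gamma)\alpha-\eta F$ is nef, and put $D=\alpha-\eta F$. Since $D\cdot F=1$, lemma \ref{sesh} gives $\epsilon(D;y)\geq1$ for $y\notin Y_0$. Apply (b) with $\theta=\eta/4$. Take $\mf u_1=\mf u_f$ with $s_1=\eta n/2$, and $\mf u_2=\mf u_Y$ with $s_2=n$. Using (a) we get
$$s\alpha-B=\frac{\eta n}{4}\,\alpha-2H+\Big(\frac{\eta n}{2}-2g(T)\Big)F ,$$
so (3) holds for large $n$.

To prove (1), let $\mc I=\mc I_\Delta/\mf u_f$ be the ideal of the diagonal in $X\times_TX$. It is flat over the first factor, and its fibres are ideals of points on the integral curves $F$. The sheaf $\mc I_\Delta/(\mf u_1+\mf u_2)$ is the cokernel of $\mc I(-X\times Y)\to\mc I$. This map is injective on every fibre, because $Y$ contains no $F$. So the cokernel is flat over $X$ and its support is finite over $X$. Applying $\Phi$ gives (1).

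\emph{Case} (III). Take for $\mf u_1,\mf u_2$ the ideals attached to the two projections, and $s_1=s_2=n$. Then $\mf u_1+\mf u_2=\mc I_\Delta$, which gives (1). By (a) we get $s\alpha-B\equiv\sum_i(n-2g(T_i))F_i$, so (3) holds for large $n$.
\end{proof}

\subsection{A Chinese remainder argument}
Fix $U_1,U_2$ as in proposition \ref{gain}. The sheaves $M/U_1$, $M/U_2$ and $M/(U_1+U_2)$ are locally free. Hence $M$ has local bases in which $U_1$ and $U_2$ are both spanned by basis vectors. We call these bases \emph{adapted}. Write $m=m_1+m_2$ with $m_1,m_2\geq0$, and consider the multiplication maps
$$\nu_l:\Lambda^{m_1}U_1\otimes\Lambda^{m_2}U_2\otimes\Lambda^lM\to\Lambda^{m+l}M .$$

\begin{pps}\label{crt}
If $\eps$ is small enough, then in the range \eqref{range} multiplication induces a surjection
$$H^1\big(U_1^{\otimes m_1}\otimes U_2^{\otimes m_2}\otimes\Lambda^{k-m}M\otimes L\big)\to H^1(\Lambda^kM\otimes L).$$
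\end{pps}
\begin{proof}
Exterior powers are direct summands of tensor powers, so it suffices to treat $\nu_{k-m}$. Let $\mc P\subset\Lambda^kM$ be its image, and put $\mc K_l=\ker\nu_l$.

\emph{Step 1: every class comes from $H^1(\mc P\otimes L)$.} In an adapted basis, $F^m_{U_i}$ is spanned by the monomials with at least $m$ factors in $U_i$. A monomial which lies in neither $F^m_{U_1}$ nor $F^m_{U_2}$ has degree less than $2m+\operatorname{rk}M/(U_1+U_2)$. This is less than $k$ for $\eps<1/4$. Hence the sequence
$$0\to F^m_{U_1}\cap F^m_{U_2}\to\Lambda^kM\to\Lambda^kM/F^m_{U_1}\oplus\Lambda^kM/F^m_{U_2}\to0$$
is exact. By propositions \ref{fixed} and \ref{fibred}, every class in $H^1(\Lambda^kM\otimes L)$ comes from the first term. A monomial with at least $m$ factors in each $U_i$ has $m_1$ factors in $U_1$ and $m_2$ other factors in $U_2$. So $F^m_{U_1}\cap F^m_{U_2}\subset\mc P$.

\emph{Step 2: $H^2(\mc K_{k-m}\otimes L)=0$.} In an adapted basis, $\nu_l$ sends each basis element $e_I\otimes e_J\otimes e_R$ to zero or to a monomial, up to sign. So $\mc K_l$ is spanned by the basis elements in which some index is repeated, and by binomials $e_I\otimes e_J\otimes e_R\pm e_{I'}\otimes e_{J'}\otimes e_{R'}$ with $I\sqcup J\sqcup R=I'\sqcup J'\sqcup R'$. In the second case $|R\cap R'|\geq l-m$. It follows that multiplication
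$$\mc K_m\otimes\Lambda^{k-2m}M\to\mc K_{k-m}$$
is surjective.

Put $U_{12}=U_1\cap U_2=\Phi(\mf u_1\cap\mf u_2)$ and
$$\gr M=U_{12}\oplus U_1/U_{12}\oplus U_2/U_{12}\oplus M/(U_1+U_2).$$
By lemma \ref{pres}, $(\gr M)(e'A)$ is globally generated for some constant $e'$. The adapted bases reduce the structure group of $M$ to the stabilizer of two subspaces. The reductive quotient of this group is the product of the general linear groups of the four summands of $\gr M$. The bundle $\mc K_m$ is associated with a subrepresentation of the $2m$-th tensor power of the standard representation. A composition series therefore gives a filtration of $\mc K_m$ whose quotients are direct summands of $(\gr M)^{\otimes2m}$. These are quotients of sums of copies of $\cO(-2me'A)$.

For small $\eps$, lemma \ref{H2} gives $H^2(\Lambda^{k-2m}M\otimes L(-2me'A))=0$. Since $H^2$ is right exact on a surface, step 2 follows. Consequently $\nu_{k-m}$ induces a surjection onto $H^1(\mc P\otimes L)$, and step 1 completes the proof.
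\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{main}
Let $X$ be a smooth projective surface, $A$ an ample divisor and $P$ a divisor. Let $\delta$ and $\kappa$ be integers satisfying \eqref{H} and \eqref{G}. Then, for $d\gg0$ and $L=dA+P$,
$$H^1(\Lambda^kM_L\otimes L^{q})=0\qquad\text{for all } k\leq\delta d+\kappa,\ q\geq1 .$$
Hence $L$ has property $N_{\delta d+\kappa-1}$.
\end{theorem}
\begin{proof}
Take $U_i$, $s_i$, $s$, $B$ and $\mc F$ as in proposition \ref{gain}, and then a rational $\eps<1/4$ as in proposition \ref{crt}. Apply proposition \ref{first} with $\theta=\eps/(2s\delta)$. It gives the vanishing if $q\geq2$ or if $k<(\delta-\eps)d$. So let $q=1$ and let $k$ be in the range \eqref{range}.

Put $n=\lfloor\eps d/s\rfloor$, $m_i=ns_i$ and $m=ns$. After reordering the factors, the surjection of proposition \ref{crt} factors through
$$H^1(\mc F^{\otimes n}\otimes\Lambda^{k-m}M\otimes L).$$
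The sheaf $\mc F^{\otimes n}$ has a presentation $\cO(-(n-1)B-eA)^{\oplus}\to\cO(-nB)^{\oplus}\to\mc F^{\otimes n}\to0$. It is therefore enough to prove that
$$H^1\big(\Lambda^{k-m}M(L-nB)\big)=0,\qquad H^2\big(\Lambda^{k-m}M(L-(n-1)B-eA)\big)=0 .$$
We have
$$L-nB-(k-m)\alpha=(\delta d-k+n)\,\alpha+P+n\big((s-1)\alpha-B\big).$$
The last summand is nef. Moreover $\delta d-k+n\geq\eps d/s-O(1)$, whereas $\theta(k-m)\leq\eps d/(2s)+O(1)$. The difference grows linearly with $d$, so it absorbs the constant of proposition \ref{first} and the fixed divisors $P$ and $B-eA$. Both groups vanish by that proposition. The last assertion follows from \eqref{crit}.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{Adjoint bundles}

\begin{theorem}\label{mukai}
Let $X$ be a smooth complex projective surface, $A$ an ample divisor with $A^2\geq2$ and $B$ a nef divisor. There is an integer $p_0$ such that $K_X+(p+3)A+B$ has property $N_p$ for all $p\geq p_0$. In particular, so does $K_X+(p+4)A+B$.
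\end{theorem}
\begin{proof}
Condition \eqref{H} holds with $\delta=1$. Put $P=K+B$. A minimal curve $C$ has $C^2\leq0$, so adjunction gives $P\cdot C\geq2p_a(C)-2$. Thus \eqref{G} holds with $\kappa=-2$. By theorem \ref{main}, $K+dA+B$ has property $N_{d-3}$ for $d\gg0$.
\end{proof}

\subsection{The Green--Lazarsfeld index}

\begin{theorem}\label{index}
Let $X$ be a smooth complex projective surface, $A$ an ample divisor and $\delta$ the least $A$-degree of a curve on $X$. Suppose that $A^2\geq2\delta^2$ and that some curve of degree $\delta$ has positive arithmetic genus. Then, for every divisor $P$ and for $d\gg0$,
$$\ind(dA+P)=\delta d-1+\min\big\{\,P\cdot C-2p_a(C)\ \big|\ A\cdot C=\delta,\ p_a(C)\geq1\,\big\}.$$
\end{theorem}
\begin{proof}
The minimum exists, because the curves of degree $\delta$ form a bounded family. Call it $\kappa$, and let it be attained by a curve $C$ of arithmetic genus $g$. By theorem \ref{main} we only have to show that $N_p$ fails for $p=\delta d+\kappa$. We use the secant construction of \cite{GL}.

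We have $L\cdot C=2g+p$ and $h^0(C,L)=g+p+1$. Choose a nonzero section $\sigma$ of $L|_C\otimes\omega_C^{-1}$, with divisor $D$. Put $W=H^0(C,L)/\sigma H^0(\omega_C)$, which has dimension $p+1$. The kernel $\mc N$ of the surjection $W\otimes\cO_C\to L|_D$ is a vector bundle of rank $p+1$ with determinant $\cO_C(-D)$. The natural map $M|_C\to\mc N$ is surjective wherever some section in $\sigma H^0(\omega_C)$ is nonzero. Since $g\geq1$, this is the case at a general point. We obtain a nonzero map
$$\Lambda^{p+1}M\otimes L|_C\to L|_C(-D)\simeq\omega_C .$$
By duality $H^1(C,\Lambda^{p+1}M\otimes L|_C)\neq0$. Lemma \ref{H2} gives $H^2(\Lambda^{p+1}M\otimes L(-C))=0$. Hence $H^1(\Lambda^{p+1}M\otimes L)\neq0$, and $N_p$ fails by \eqref{crit}.
\end{proof}

\begin{remark}
Suppose that $A^2\geq2$ and that $X$ contains a curve $C$ with $A\cdot C=1$, $C^2=0$ and $p_a(C)\geq1$. Then theorem \ref{index} gives $\ind(K+dA)=d-3$ for $d\gg0$. So the coefficient $p+3$ in theorem \ref{mukai} is optimal. This applies to the surface of \cite{CP}, which is the product of a curve of genus $2$ and an elliptic curve. There $A^2=2$, and $A$ has degree $1$ on the fibres of genus $2$.
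\end{remark}

\appendix

\section{Kernel bundles on nonreduced curves}

We use Green's linear syzygy theorem \cite{G2} in the form of \cite[Theorem 7.1]{Ei}. Let $V\otimes W\to W'$ be a linear map between finite dimensional spaces, with $W\neq0$. Let $R\subset V\otimes W$ be the affine variety of decomposable tensors in its kernel. Then the Koszul map $\Lambda^iV\otimes W\to\Lambda^{i-1}V\otimes W'$ is injective for $i>\max\{\dim W-1,\ \dim R\}$.

\begin{lemmaa}\label{green}
Let $Z$ be a curve on a smooth projective surface, $G$ a globally generated line bundle on $Z$, and $k\geq0$. Suppose that for every $0<Z'\leq Z$ with $h^1(\cO_{Z'})\neq0$ the restriction $H^0(Z,G)\to H^0(Z',G)$ has rank at least $h^1(\cO_{Z'})+k+1$. Then $H^1(Z,\Lambda^jM_G\otimes G)=0$ for all $j\leq k$.
\end{lemmaa}
\begin{proof}
Put $V=H^0(Z,G)$, of dimension $r+1$, and $W=H^0(\omega_Z)$. We may assume that $j\leq r$. Since $\det M_G=G^{-1}$, the dual of our group is
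$$H^0(\Lambda^{r-j}M_G\otimes\omega_Z)=\ker\big(\Lambda^{r-j}V\otimes W\to\Lambda^{r-j-1}V\otimes H^0(\omega_Z\otimes G)\big).$$
If $W=0$ there is nothing to prove. Otherwise the hypothesis for $Z'=Z$ gives $r-k\geq\dim W$. It remains to show that $\dim R<r-k$.

Let $w\in W$ be nonzero. Since $\omega_Z$ has no sections of finite support, the annihilator of $w$ is the ideal of a curve $Z'\leq Z$. Then $w$ lies in the subspace $H^0(\omega_{Z'})\subset W$, of dimension $h^1(\cO_{Z'})$. For $v\in V$ we have $vw=0$ if and only if $v|_{Z'}=0$. By hypothesis these $v$ form a space of dimension at most $r-k-h^1(\cO_{Z'})$. The tensors $v\otimes w$ attached to $Z'$ therefore lie in a variety of dimension at most $r-k-1$. There are only finitely many $Z'$, so the lemma follows.
\end{proof}

\section{Slopes of direct images}

\begin{lemmaa}\label{slope}
Let $w:W\to T$ be a morphism from a projective scheme to a smooth projective curve, $\mc A$ an ample line bundle and $\mc R$ a coherent sheaf on $W$. There is a number $c$ such that, for all $d\geq1$, every nonzero locally free subsheaf of $w_*(\mc R\otimes\mc A^d)$ has $\mu^+\leq cd$.
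\end{lemmaa}
\begin{proof}
We may divide $\mc R$ by its $\cO_T$-torsion. Choose a filtration of $\mc R$ on the generic fibre of $w$ whose quotients are line bundles on integral subschemes, and extend it to $W$ by saturation. The quotients are then torsion free sheaves of rank one on subvarieties which dominate $T$. Each of them embeds in the restriction of a power of $\mc A$. Since $w_*$ is left exact, we may assume that $W$ is integral of dimension $n\geq1$, that it dominates $T$, and that $\mc R=\cO_W$.

Let $l$ be an integer with $l+g(T)-1<\mu^+(w_*\mc A^d)$. By Riemann--Roch, a line bundle $\lambda$ of degree $l$ admits a nonzero map to $w_*\mc A^d$. So $\mc A^d\otimes w^*\lambda^{-1}$ has a nonzero section. Intersecting with $c_1(\mc A)^{n-1}$ gives $l\,(c_1(\mc A)^{n-1}\cdot W_t)\leq d\,c_1(\mc A)^n$, where $W_t$ is a fibre of $w$. This bounds $l$ linearly in $d$.
\end{proof}

\end{document}
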